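\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{algorithm}{Algorithm}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\X}{\mathsf{x}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Adaptive Solution of the Wave Equation\\ at Almost the Cost of a Single Time-Step}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Local time-stepping lets explicit methods follow a locally refined mesh, but it still updates an element of diameter $h$ about $T/h$ times. We show that this factor can be removed for the wave equation with a smooth variable speed on a periodic domain of any dimension $d\ge2$. Suppose that at each time the solution can be approximated within $\eps$ in the energy norm on some adaptive finite element mesh with $N$ elements. Then a deterministic algorithm, which knows neither the meshes nor $N$, computes the solution at time $T$ within $O(\eps)$ in $O((\Lambda/\eps)^\delta(N_0+N))$ operations. Here $N_0$ is the length of the input, $\Lambda$ is its highest frequency, and $\delta>0$ is arbitrary. Nothing is assumed about the shape or number of wave fronts or about caustics. The key is a comparison theorem, proved with an entropy inequality along rays: up to the factor $(\Lambda/\eps)^\delta$, every solution is at least as sparse in directional wave packets as it is on its best adaptive meshes.
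\end{abstract}

\section{Introduction}

A wave that carries sharp fronts or short pulses needs a fine mesh only in a small, moving part of the domain. With explicit time integration, however, the CFL condition ties the time-step to the smallest element. Local time-stepping (LTS) lifts this global constraint by advancing each region with its own step. Its purpose is to make the computational work reflect the resolution that the solution actually needs.

Leapfrog based LTS methods were introduced in \cite{DG09} and extended to several levels in \cite{DG15}. Stabilized versions converge optimally under a CFL condition that involves only the coarse mesh \cite{GMS21,CH24}. Grote, Michel and Sauter \cite{GMS24} proved this for sources sampled at every local step, and their paper is our starting point. In \cite{GLS25}, LTS is combined with a posteriori estimates and changing meshes. These results do not compare the work with the best that adaptivity could achieve. Moreover, even with ideal meshes, LTS visits an element of diameter $h$ about $T/h$ times.

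For elliptic problems such a comparison is available. Adaptive wavelet and finite element methods attain the rate of best nonlinear approximation at linear cost \cite{CDD01,BDD04,St07}, and instance optimality is known as well \cite{DKS16}; see \cite{FGN26} for a recent space-time result. We know of no published counterpart for the wave equation in dimension $d\ge 2$. One obstacle is that the wave propagator is not sparse in wavelet or finite element bases.

It is sparse in frames of parabolically scaled wave packets, or curvelets \cite{Sm98,CD05}. This and related facts underlie methods with time-steps far beyond the CFL limit \cite{DY09,CDY09,DY12}, whose cost is at best proportional to the size of a \emph{uniform} grid. Sparsity of the solution has been exploited for one-dimensional waves \cite{DP11}, and adaptive schemes that are optimal relative to ridgelet approximation exist for transport equations \cite{GO16}. To compete with adaptive meshes, one has to know that wave packets are sparse whenever the meshes are. For a single function this is false, since one wavelet of frequency $\lambda$ splits into $\lambda^{(d-1)/2}$ curvelets.

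{\bf Main contributions.}
We prove that it is true for solutions of the wave equation. If all snapshots of a solution on $[0,T]$ can be approximated within $\eps$ by $N$ finite elements or $N$ wavelets, then every snapshot can be approximated within $O(\eps)$ by $O((\Lambda/\eps)^\delta N)$ curvelets. The same holds for a whole family of frames between wavelets and curvelets (Theorem \ref{thm:sparse} and Lemma \ref{lem:mesh}). Passing through these frames with thresholding gives an algorithm whose total work is
\[
O\bigl((\Lambda/\eps)^\delta\,(N_0+N(u,\eps))\bigr),
\]
where $N(u,\eps)$ is at most the size of the best adaptive mesh for the hardest snapshot (Theorem \ref{thm:main}). The bound holds for each individual solution and contains no factor for the number of time-steps. For example, a pulse of width $h$ along a hypersurface occupies $N\sim h^{1-d}$ elements at fixed accuracy. Leapfrog on a uniform mesh then needs at least of order $h^{-d-1}$ operations, and ideal LTS or a fast method on a uniform grid at least of order $h^{-d}$. Our bound is $h^{1-d-\delta}$.

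The sparsity of the propagator (Lemma \ref{lem:matrix}) is a variant of \cite{Sm98,CD05}, the staged change of frame resembles the butterfly algorithm \cite{CDY09}, and thresholding is used as in \cite{CDD01}. That a ray is determined by two of its points is the simplest case of the slicing method for the Kakeya problem \cite{Bo99,KT99}. Combining it with local orthogonality on many scales is in the spirit of decoupling theory \cite{BD15,BHS20}, where entropy inequalities have also appeared recently \cite{Dec26}. We use no decoupling or Kakeya estimate.

Ours is a complexity result. The constants grow quickly as $\delta\to0$, and we report no experiments. Boundaries and nonsmooth wave speeds are not covered, so the corner singularities that also motivate LTS remain outside the theory.

{\bf Outline.}
Section \ref{sec:method} introduces the frames, the adaptive benchmark and the algorithm. Section \ref{sec:theory} proves the comparison theorem and the complexity bound. Section \ref{sec:source} adds source terms that are smooth in time. The matrix estimates are proved in the Appendix.

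\section{Adaptive Wave Packet Method}\label{sec:method}

\subsection{The Wave Equation}

Let $\Omega=\mathbb R^d/2\pi\mathbb Z^d$, $d\ge2$, with normalized measure. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\Omega)$ and of $\ell^2$. For a positive $c\in C^\infty(\Omega)$ we consider real solutions of
\begin{equation}\label{wave}
\partial_t^2u-\nabla\cdot(c^2\nabla u)=0\qquad\text{in }\Omega\times(0,T).
\end{equation}
The mean of $u$ is affine in $t$ and decouples, so we take it to be zero. The quantity to be computed is
\[
z(t)=(\nabla u(t),\partial_tu(t)),\qquad\text{normalized by }\ \sup_{t\in[0,T]}\|z(t)\|\le1 .
\]
Its $L^2$-norm is equivalent to the energy norm. On functions of mean zero let $P=(-\nabla\cdot c^2\nabla)^{1/2}$ and $U(t)=e^{-\ii tP}$. The function $w=Pu+\ii\,\partial_tu$ satisfies
\[
w(t)=U(t)w(0),\qquad w=Rz,\qquad z=\operatorname{Re}Dw,
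\]
where $R(z',z'')=-P^{-1}\nabla\cdot(c^2z')+\ii z''$ and $Dw=(\nabla P^{-1}w,-\ii w)$. By \cite{Se67}, the components of $R$ and $D$ are classical pseudodifferential operators of order zero. The terms of their symbols are explicit expressions in derivatives of $c$.

Let $\Phi_t$ be the ray flow on points $\X=(x,\omega)\in\Omega\times\mathbb S^{d-1}$,
\begin{equation}\label{rays}
\dot x=c(x)\,\omega,\qquad \dot\omega=-\nabla c+(\omega\cdot\nabla c)\,\omega .
\end{equation}
We use the classical construction of geometrical optics \cite{La57}, \cite[Ch.~VIII, XII]{Ta81} in the following form. There is $\tau_*>0$ such that, for $|t|\le\tau_*$, the problem $\partial_t\varphi+c|\nabla_x\varphi|=0$, $\varphi|_{t=0}=x\cdot\xi$, has a smooth solution. It is homogeneous of degree one in $\xi\ne0$, the difference $\varphi-x\cdot\xi$ is periodic in $x$, and $\frac12|\xi|\le|\nabla_x\varphi|\le2|\xi|$. Moreover,
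\begin{equation}\label{canon}
\Phi_t\bigl(\nabla_\xi\varphi(x,\omega),\omega\bigr)=\bigl(x,\nabla_x\varphi(x,\omega)/|\nabla_x\varphi(x,\omega)|\bigr).
\end{equation}
If $B$ is a classical pseudodifferential operator of order at most zero, then for every $J$
\begin{equation}\label{wkb}
\bigl\|U(t)Be^{\ii x\cdot\xi}-a_J(x,\xi)e^{\ii\varphi(x,\xi)}\bigr\|\le C_J|\xi|^{-J},\qquad\xi\in\mathbb Z^d\setminus\{0\},
\end{equation}
uniformly in $|t|\le\tau_*$. Here $a_J$ is a finite sum of smooth terms, periodic in $x$ and homogeneous of degree at most zero in $\xi$, which solve transport equations along the rays. The operators $U(t)B$ are uniformly bounded on every $H^q(\Omega)$. Below, $B$ is always the identity or a component of $R$ or $DP^{-k}$, $k\ge 0$.

We choose $\tau_*\le\min\{1,1/\max c\}$ small enough for Lemma \ref{lem:geom}, and such that $T/\tau_*\ge2$ is an integer.

\subsection{Wavelets and Wave Packets}

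Let $\lambda$ run through the \emph{bands} $1,2,4,\dots$, and fix a real $\vartheta\in C_c^\infty((\frac12,2))$ with $\sum_\lambda\vartheta(s/\lambda)^2=1$ for $s\ge1$. Given a band and an \emph{aperture} $\rho\in[\lambda^{-1/2},1]$, we choose directions $\omega$ by normalizing a uniform grid on the surface of a cube, with spacing a small multiple of $\rho$. Let $\theta_\omega$ be real functions on $\mathbb S^{d-1}$ with $\sum_\omega\theta_\omega^2=1$, supported within distance $\rho/4$ of $\omega$, and with derivatives of order $k$ bounded by $O(\rho^{-k})$. Set $\chi_{\lambda,\omega}(\xi)=\vartheta(|\xi|/\lambda)\theta_\omega(\xi/|\xi|)$.

Complete $\omega$ to an orthonormal basis $\omega,e_2,\dots,e_d$. Let $\Gamma\subset\mathbb Z^d$ be the lattice spanned by the integer vectors nearest to $C_d\lambda\omega,C_d\lambda\rho e_2,\dots,C_d\lambda\rho e_d$. For a large enough constant $C_d$, distinct integer points in the support of $\chi_{\lambda,\omega}$ are distinct modulo $\Gamma$. With the dual lattice $\Gamma^*$, the set $\mathcal Y=2\pi\Gamma^*/2\pi\mathbb Z^d\subset\Omega$ is a grid with spacing $\sim1/\lambda$ along $\omega$ and $\sim1/(\lambda\rho)$ across. For $\alpha=(\lambda,\omega,y)$ with $y\in\mathcal Y$, define the packet
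\[
\psi_\alpha(x)=(\#\mathcal Y)^{-1/2}\sum_{\xi\in\mathbb Z^d}\chi_{\lambda,\omega}(\xi)e^{\ii\xi\cdot(x-y)},\qquad \X_\alpha=(y,\omega).
\]
A band contains $O(\lambda^d)$ packets. By orthogonality of the characters of $\mathcal Y$,
\begin{equation}\label{band}
\sum_{\omega,y}(v,\psi_\alpha)\psi_\alpha=\sum_\xi\vartheta(|\xi|/\lambda)^2\,\hat v(\xi)e^{\ii\xi\cdot x}
\end{equation}
for every aperture. We make all choices symmetric in $\pm\omega$, so that $\overline{\psi_{\lambda,\omega,y}}=\psi_{\lambda,-\omega,y}$. Real parts can then be taken directly on coefficients.

Taking $\rho=1$ in all bands gives a tight \emph{wavelet} frame for the functions of mean zero. Its analysis operator is $\W v=((v,\psi_\alpha))_\alpha$, applied componentwise to vector fields. For a sequence $\bb$ we denote by $\sigma_N(\bb)$ the $\ell^2$-norm of what remains after its $N$ largest entries are removed.

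\subsection{Adaptive Finite Element Approximation}

Fix a polynomial degree $p$ and a finite set $\mathcal V\subset\mathbb Z^d\setminus\{0\}$. A partition of $\Omega$ into finitely many convex polytopes is an \emph{admissible mesh} if the following holds for every $g\in\{1,\frac12,\frac14,\dots\}$: all facets of elements of diameter at least $g$ lie in the hyperplanes
\begin{equation}\label{planes}
\{x:\ \nu\cdot x\in2\pi g\mathbb Z\},\qquad\nu\in\mathcal V .
\end{equation}
For suitable $\mathcal V$ this includes all quadtree and octree meshes. It also includes all meshes obtained by newest vertex bisection from a fixed triangulation with vertices in $2\pi\mathbb Q^d$. Hanging nodes and arbitrary grading are allowed.

\begin{definition}
$N(u,\eps)$ is the smallest $N\ge1$ with the following property. For each $t\in[0,T]$ there are a piecewise polynomial $v$ of degree $p$ on an admissible mesh with at most $N$ elements and a sequence $\bb$ with at most $N$ nonzero entries such that
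\begin{equation}\label{bench}
\|z(t)-v-\W^*\bb\|\le\eps,\qquad\|v\|,\|\bb\|\le2 .
\end{equation}
\end{definition}

The mesh may be chosen anew at each time, with full knowledge of $u$. Taking $\bb=0$ shows that any conforming or discontinuous Galerkin method of degree $p$ on admissible meshes needs at least $N(u,\eps)$ elements at some time to keep its energy error below $\eps\le 1$. Taking $v=0$ shows that best $N$-term wavelet approximation is covered too.

\subsection{The Algorithm}

As in adaptive wavelet methods \cite{CDD01}, the initial data are given by finitely many coefficients. The input consists of $0<\eps\le1$ and a sequence $\bb^0$ with
\begin{equation}\label{input}
\|\bb^0-\W z(0)\|\le\eps,\qquad \bb^0\text{ has $N_0$ nonzero entries, all in bands }\lambda\le\Lambda ,
\end{equation}
where $\Lambda\ge1$. We count operations on real numbers. A point evaluation of an elementary function, the integer part, a cutoff function, or $c$ or one of its derivatives counts as one operation.

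Fix an integer $m\ge8$ and put $n=m^2$. Let $K$ be the smallest power of two with $K^{n-1}\ge\Lambda/\eps$ and $K\ge K_0$. Set
\[
L=K^n,\qquad\tau_j=\tau_*K^{j-n},\qquad\tau_{j,\lambda}=\max\{\tau_j,1/\lambda\},\qquad j=0,\dots,n .
\]
Throughout, $\kappa$ denotes constants that depend only on $d$. Constants $C$ may depend on $d,c,T,p,\mathcal V,m$, but not on $K,\eps,\Lambda,u$. The constant $K_0$ is of the second kind and is taken sufficiently large. A quantity is \emph{negligible} if it is bounded by $C_qK^{-q}$ for every $q$. This property survives multiplication by a fixed power of $L$, and $\eps\ge1/L$.

The frame of \emph{level} $j$ consists of the bands $\lambda\le L$ with apertures $\rho=(\lambda\tau_{j,\lambda})^{-1/2}$. Its index set $I_j$ has at most $L^{d+1}$ elements, and its analysis operator $\W_j$ has norm at most one. Level $0$ is the wavelet frame cut off at band $L$, and level $n$ consists of curvelets. A packet of level $j$ keeps its shape for a time $\tau_j$.

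For $0<\tau\le1$ and $s^2\le\ell$, put $r=s\sqrt\tau$ and $\rho=s/\sqrt\tau$, and define
\begin{equation}\label{dist}
\dist_{\tau,s,\ell}(\X,\X')=\min_\Delta\max\Bigl\{\frac{|\Delta|}{r},\frac{|\omega-\omega'|}{\rho},\Bigl(\frac{|\omega\cdot\Delta|}{\ell}\Bigr)^{1/2},\Bigl(\frac{|\omega'\cdot\Delta|}{\ell}\Bigr)^{1/2}\Bigr\}.
\end{equation}
Here $\Delta\in\mathbb R^d$ runs through the representatives of $x'-x$. Replacing $(s,\ell)$ by $(As,A^2\ell)$ divides the distance by $A$. The natural distance for packets is
\[
d_{j,\lambda}=\dist_{\tau_{j,\lambda},\,\lambda^{-1/2},\,1/\lambda}.
\]
In this distance the points $\X_\alpha$ of level $j$ and band $\lambda$ are $C^{-1}$-separated, and every point lies within $C$ of one of them. The distances $d_{j,\lambda}$ and $d_{j+1,\lambda}$ differ by a factor of at most $\sqrt K$.

\begin{definition}
Let $\alpha\in I_j$, $\beta\in I_{j'}$, $|j-j'|\le1$, $l=\max\{j,j'\}$ and $|t|\le\tau_l$. We call $\beta$ a \emph{$t$-neighbor} of $\alpha$ if $\lambda_\alpha,\lambda_\beta<K^2$, or if
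\[
1/16\le\lambda_\beta/\lambda_\alpha\le16\qquad\text{and}\qquad d_{l,\lambda_\alpha}(\Phi_t\X_\alpha,\X_\beta)\le K^3 .
\]
\end{definition}

Consider the following list of $k_*=2n+2+T/\tau_*$ matrices $G^1,\dots,G^{k_*}$:
\begin{align*}
&\W_0R\W_0^*; &&\W_{j+1}\W_j^*\quad(j=0,\dots,n-1); &&\W_nU(\tau_*)\W_n^*\quad(T/\tau_*\text{ times});\\
& &&\W_{j}\W_{j+1}^*\quad(j=n-1,\dots,0); &&\W_0D\W_0^* .
\end{align*}
They convert $z$ to $w$, pass from wavelets to curvelets, advance in time, and convert back.

\begin{algorithm}\label{alg}
Let $A_*$ be a sufficiently large constant of the same kind as $C$.
\begin{enumerate}
\item For $k=1,\dots,k_*$:
\begin{enumerate}
\item Compute $\tilde\bb^k\approx G^k\bb^{k-1}$, using only the matrix entries that join the support of $\bb^{k-1}$ to its neighbors.
\item Obtain $\bb^k$ by discarding entries of $\tilde\bb^k$ in order of increasing modulus, as long as the discarded part has norm at most $A_*^{k+1}\eps$.
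\end{enumerate}
\item Return the sequence $\bb$ obtained by taking the real part of $\bb^{k_*}$, that is, $\bb_{\lambda,\omega,y}=\frac12\bigl(\bb^{k_*}_{\lambda,\omega,y}+\overline{\bb^{k_*}_{\lambda,-\omega,y}}\bigr)$.
\end{enumerate}
\end{algorithm}

The number of stages does not depend on $\eps$ or $\Lambda$, so accuracy is easy to control. The difficulty is to show that all the vectors $\bb^k$ stay short.

\section{Complexity Theory in the Energy Norm}\label{sec:theory}

By \eqref{input} and \eqref{band}, the Fourier modes of $z(0)$ with $|\xi|\ge2\Lambda$ have norm at most $\eps$. We remove them from the initial data, which changes $z(t)$ by at most $C\eps$ for all $t$. Until the proof of Theorem \ref{thm:main} is complete, $z$ and $w$ refer to this modified solution. It satisfies \eqref{bench} with $C\eps$ in place of $\eps$ and $N=N(u,\eps)$. Its $H^q$-norms are $O(\Lambda^q)$, and $L\ge K\Lambda$. Hence, for all $j$ and $t$,
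\begin{equation}\label{recon}
w(t)-\W_j^*\W_jw(t)\quad\text{and}\quad z(t)-\W_j^*\W_jz(t)\quad\text{are negligible.}
\end{equation}

\subsection{Transport of Packets along Rays}

\begin{lemma}\label{lem:geom}
Let $\dist=\dist_{\tau,s,\ell}$ with $0<\tau\le1$ and $s^2\le\ell$.
\begin{enumerate}
\item[(a)] $\dist(\X,\X'')\le2\max\{\dist(\X,\X'),\dist(\X',\X'')\}$. A set of diameter at most $A\ge1$ contains at most $CA^{2d}$ points with mutual distances greater than one.
\item[(b)] $\dist(\Phi_t\X,\Phi_t\X')\le C\dist(\X,\X')$ for $|t|\le\tau$.
\item[(c)] If the positions of two rays are within $r_0\le1$ of each other at the times $0$ and $t$, where $0<|t|\le\tau_*$, then their initial directions differ by at most $Cr_0/|t|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim follows from $|\omega\cdot\Delta|\le|\omega'\cdot\Delta|+|\omega-\omega'||\Delta|$ and $r\rho\le\ell$. On $\mathbb R^d\times\mathbb S^{d-1}$, a ball of radius $A$ has measure comparable to
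\[
\min\{A\rho,1\}^{d-1}(Ar)^{d-1}\min\{Ar,A^2\ell\},
\]
so the second claim follows by comparing volumes.

(b) By scaling we may assume $\dist(\X,\X')=1$. Let $\Delta(t)$ and $\eta(t)$ be the differences of the positions and of the directions. Since $r=\tau\rho\le\rho$, Gronwall's inequality gives $|\Delta|+|\eta|\le C\rho$, and then $|\Delta|\le r+C\tau\rho\le Cr$. Using \eqref{rays} and $\omega\cdot\omega'=1-|\eta|^2/2$, we get
\[
\frac{d}{dt}(\omega\cdot\Delta)=(\omega\cdot\nabla c)(\omega\cdot\Delta)+\bigl[c(x')-c(x)-\nabla c(x)\cdot\Delta\bigr]-\tfrac12c(x')|\eta|^2 .
\]
The last two terms are $O(\rho^2)$. Hence $|\omega\cdot\Delta|\le C(\ell+\tau\rho^2)\le C\ell$, and the same holds for $\omega'$.

(c) Start with the representative $|\Delta(0)|\le r_0$. Then $|\Delta(t)|\le3<\pi$, so $\Delta(t)$ is still the shortest representative, and $|\Delta(t)|\le r_0$. From \eqref{rays},
\[
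\Delta(t)=\Delta(0)+t\,c(x(0))\,\eta(0)+O\bigl(|t||\Delta(0)|+t^2|\eta(0)|\bigr).
\]
For small $\tau_*$ this implies the claim.
\end{proof}

\begin{lemma}\label{lem:matrix}
Let $\alpha\in I_j$, $\beta\in I_{j'}$, $|j-j'|\le1$ and $|t|\le\tau_{\max\{j,j'\}}$. Then $(U(t)B\psi_\alpha,\psi_\beta)$ is negligible unless $\beta$ is a $t$-neighbor of $\alpha$. Each $\alpha$ has at most $K^\kappa$ such neighbors. For every $q$, they can be listed, and the corresponding entries computed with error $O(K^{-q})$, in $O(K^\kappa)$ operations.
\end{lemma}

The proof is in the Appendix. It is essential that $\kappa$ depends neither on $q$ nor on $m$.

\subsection{Sparsity of Wave Packets via Entropy}

We write $H$ for the Shannon entropy of random variables with finitely many values. For each triple $(\tau,s,\ell)$, choose a maximal set of points with mutual distances greater than one, and assign every point of $\Omega\times\mathbb S^{d-1}$ to one of them at distance at most one. This gives a partition into \emph{cells} of diameter at most two. For a random point $Z$, let $H_{\tau,s,\ell}(Z)$ be the entropy of its cell. Lemma \ref{lem:geom}(a) gives the following rule: if each value of a random variable $Y$ confines $Z$ to a set of diameter at most $A\ge1$, then
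\begin{equation}\label{rule}
H(\text{cell of }Z\mid Y)\le2d\log A+C .
\end{equation}

\begin{lemma}\label{lem:two}
Let $K\tau\le\tau_*$, $Ks^2\le\ell$, $s\le\frac12$ and $t=\pm K\tau$. Then every random point $Z$ satisfies
\[
H_{K\tau,s\sqrt K,\ell}(Z)+H_{K\tau,s/\sqrt K,\ell}(Z)\le H_{\tau,s,\ell}(Z)+H_{\tau,s,\ell}(\Phi_tZ)+C .
\]
\end{lemma}

\begin{proof}
Let $X_0$ and $X_1$ be the cells of $Z$ and $\Phi_tZ$ for $(\tau,s,\ell)$. They resolve position and direction to accuracy $(r,\rho)$. Let $X_+$ and $X_-$ be the cells of $Z$ for $(K\tau,s\sqrt K,\ell)$ and $(K\tau,s/\sqrt K,\ell)$. Their resolutions are $(Kr,\rho)$ and $(r,\rho/K)$.

The distance that defines $X_+$ is the weakest of the three, and by Lemma \ref{lem:geom}(b) it changes only by a constant factor under $\Phi_{\pm t}$. Thus \eqref{rule} gives $H(X_+\mid X_0)\le C$ and $H(X_+\mid X_1)\le C$. By Lemma \ref{lem:geom}(c), the pair $(X_0,X_1)$ determines the direction of $Z$ up to $Cr/(K\tau)=C\rho/K$. Thus $H(X_-\mid X_0,X_1)\le C$. Submodularity of entropy now yields
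\begin{align*}
H(X_-)+H(X_+)&\le H(X_0,X_1,X_+)+H(X_+)+C\\
&\le H(X_0,X_+)+H(X_1,X_+)+C\le H(X_0)+H(X_1)+C .
\end{align*}
\end{proof}

Next we move random packets from one level to the level below. For $\alpha\in I_j$ define the positive weights
\[
\mu_j^t(\alpha)=|(w(t),\psi_\alpha)|^2+\eta_j,\qquad\eta_j=\eps^2L^{-(d+1)(j+1)} .
\]

\begin{lemma}\label{lem:descent}
Let $t,t'\in[0,T]$ with $|t'-t|\le\tau_{j+1}$. Let $\alpha\in I_{j+1}$ be random, with $\lambda_\alpha\ge K^2$ and with law at most $A\mu_{j+1}^t$. Then there is a random $\beta\in I_j$ with law at most $CA\mu_j^{t'}$ such that, always,
\begin{equation}\label{close}
1/16\le\lambda_\beta/\lambda_\alpha\le16,\qquad d_{j+1,\lambda_\alpha}(\Phi_{t'-t}\X_\alpha,\X_\beta)\le CK^3 .
\end{equation}
\end{lemma}

\begin{proof}
Divide the packets of level $j+1$ and band $\lambda\ge K^2$ into groups $Q$, according to the cell of $\X_\alpha$ for the distance $K^{-3}d_{j+1,\lambda}$. Let $Q^*\subset I_j$ be the set of all $(t'-t)$-neighbors of members of $Q$. It is not empty, since packets of level $j$ and band $\lambda$ occur within $d_{j+1,\lambda}$-distance $C\sqrt K$ of every point. By Lemma \ref{lem:geom}(a,b), \eqref{close} holds for all $\alpha\in Q$ and $\beta\in Q^*$, and each $\beta$ belongs to at most $C$ of the sets $Q^*$.

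By \eqref{recon}, $\W_{j+1}w(t)$ equals $\W_{j+1}U(t-t')\W_j^*$ applied to $\W_jw(t')$, up to a negligible error. This matrix has norm at most one. By Lemma \ref{lem:matrix}, applied to its adjoint, the entries in rows $Q$ and columns outside $Q^*$ are negligible. Hence
\[
\sum_{\alpha\in Q}|(w(t),\psi_\alpha)|^2\le2\sum_{\beta\in Q^*}|(w(t'),\psi_\beta)|^2+\eta_j .
\]
Since $\#Q\,\eta_{j+1}\le\eta_j$, it follows that $\mu_{j+1}^t(Q)\le2\mu_j^{t'}(Q^*)$.

Given $\alpha\in Q$, choose $\beta\in Q^*$ with probability $\mu_j^{t'}(\beta)/\mu_j^{t'}(Q^*)$. The total probability of $\beta$ is at most $\sum_{Q:\,\beta\in Q^*}2A\mu_j^{t'}(\beta)\le CA\mu_j^{t'}(\beta)$.
\end{proof}

\begin{theorem}\label{thm:sparse}
Let $\eps_1\ge\eps$ and $N\ge1$, and suppose that $\sigma_N(\W_0w(t))\le\eps_1$ for all $t\in[0,T]$. Then
\[
\sigma_{K^{\kappa m}N}\bigl(\W_jw(t)\bigr)\le C\eps_1\qquad\text{for all }t\in[0,T],\quad j=0,\dots,n .
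\]
\end{theorem}

\begin{proof}
Fix a level $j_0$ and a time $t_0$. Let $M=K^{\kappa_0m}N$, with $\kappa_0=\kappa_0(d)$ chosen at the end, and set
\[
S=\sum_{\alpha\in I_{j_0},\ \lambda_\alpha\ge K^{3m}}\min\bigl\{|(w(t_0),\psi_\alpha)|^2,\ \eps_1^2/M\bigr\}.
\]
We show that $S<A\eps_1^2$ for a constant $A\ge1$. This proves the theorem. Indeed, at most $AM$ of these coefficients then have square greater than $\eps_1^2/M$, the others have squared norm at most $A\eps_1^2$, and the lower bands contain only $CK^{3md}$ packets.

Suppose that $S\ge A\eps_1^2$. Choose $\alpha_{j_0}$ at random, with probabilities proportional to the terms of $S$. No atom exceeds $1/M$, so
\begin{equation}\label{start}
H(\alpha_{j_0})\ge\log M,\qquad\text{and the law of $\alpha_{j_0}$ is at most }\mu_{j_0}^{t_0}/(A\eps_1^2).
\end{equation}
From now on $\lambda$ denotes the random band of $\alpha_{j_0}$. We shall construct $\alpha_{j_0-1},\dots,\alpha_0$ by Lemma \ref{lem:descent}. All their bands lie within a factor $16^n$ of $\lambda$, so the lemma stays applicable.

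\emph{Step 1: an averaged entropy.} Put $s_k=K^{k/2}\lambda^{-1/2}$ and $\ell=K^{2m+1}/\lambda$. For $m<k\le2m$ we have $Ks_k^2\le\ell$ and $s_k\le\frac12$. For a random $\alpha\in I_j$ define
\[
h_j(\alpha)=\frac1m\sum_{k=m+1}^{2m}H_{\tau_{j,\lambda},s_k,\ell}(\X_\alpha\mid\lambda).
\]
That is, we condition on $\lambda$, take the entropy for the partition belonging to that value, and average over $\lambda$. Clearly $h_0(\alpha_0)\le H(\alpha_0)$. At level $j_0$, each of these cells has $d_{j_0,\lambda}$-diameter at most $2K^{m+1/2}$, so it contains at most $K^{\kappa m}$ packets of band $\lambda$. Also $H(\lambda)\le\log(1+\log_2L)\le\log K$. Therefore
\begin{equation}\label{top}
h_{j_0}(\alpha_{j_0})\ge\log M-\kappa m\log K .
\end{equation}

\emph{Step 2: going down one level.} Suppose that $\alpha=\alpha_{j+1}$ has been constructed at a time $t\in[0,T]$. Choose a sign such that $t'=t\pm\tau_{j+1}\in[0,T]$. Lemma \ref{lem:descent}, for the times $t$ and $t'$, gives two random packets $\beta,\beta'\in I_j$. We claim that
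\begin{equation}\label{step}
2h_{j+1}(\alpha)\le h_j(\beta)+h_j(\beta')+C+\kappa\Bigl(\frac1m+\pi_j\Bigr)\log K,
\end{equation}
where $\pi_j$ is the probability that $\lambda\tau_j<1<\lambda\tau_{j+1}$.

Condition on $\lambda$. By \eqref{close}, the pairs $(\X_\alpha,\X_\beta)$ and $(\Phi_{t'-t}\X_\alpha,\X_{\beta'})$ have $d_{j,\lambda}$-distance at most $CK^{7/2}\le K^4$. For $k>m\ge8$ their distance for $(\tau_{j,\lambda},s_k,\ell)$ is therefore at most one.

First let $\lambda\tau_j\ge1$. Then $\tau_{j,\lambda}=\tau_j$ and $\tau_{j+1,\lambda}=K\tau_j$. Write $H_k=H_{K\tau_j,s_k,\ell}(\X_\alpha)$. Lemma \ref{lem:two} and \eqref{rule} give
\[
H_{k+1}+H_{k-1}\le H_{\tau_j,s_k,\ell}(\X_\beta)+H_{\tau_j,s_k,\ell}(\X_{\beta'})+C,\qquad m<k\le2m .
\]
When we sum over $k$, the left-hand side becomes
\[
2\sum_{k=m+1}^{2m}H_k+(H_{2m+1}-H_{2m})-(H_{m+1}-H_m).
\]
By \eqref{rule}, each of the two differences has modulus at most $d\log K+C$. Dividing by $m$ gives the conditional form of \eqref{step}, with the loss $C+\kappa m^{-1}\log K$.

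Next let $\lambda\tau_{j+1}\le1$. Then $\tau_{j,\lambda}=\tau_{j+1,\lambda}\ge|t'-t|$. By Lemma \ref{lem:geom}(b), the cell of $\X_\beta$, and likewise that of $\X_{\beta'}$, confines $\X_\alpha$ to a set of bounded diameter. So the loss is $C$. In the remaining case $\lambda\tau_j<1<\lambda\tau_{j+1}$, the same argument gives diameter $C\sqrt K$ and the loss $\kappa\log K$. Averaging over $\lambda$ proves \eqref{step}.

Let $\alpha_j$ be whichever of $\beta,\beta'$ has the larger value of $h_j$, and continue at the corresponding time.

\emph{Step 3: the wavelet level.} We have $\sum_j\pi_j\le1$, and there are at most $n=m^2$ steps. Hence \eqref{top} and \eqref{step} give
\begin{equation}\label{lower}
H(\alpha_0)\ge\log M-\kappa m\log K .
\end{equation}
By \eqref{start} and Lemma \ref{lem:descent}, the law of $\alpha_0$ is at most $C\mu_0^{t}/(A\eps_1^2)$ for some $t\in[0,T]$. Let $E$ index the $N$ largest entries of $\W_0w(t)$. Then $\mu_0^t(I_0\setminus E)\le\eps_1^2+\eps^2\le2\eps_1^2$. For a large constant $A$, the probability that $\alpha_0\notin E$ is thus at most $1/n$. Consequently
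\[
H(\alpha_0)\le\log2+\log N+\frac1n\log\#I_0\le\log N+(d+2)\log K .
\]
This contradicts \eqref{lower} if $\kappa_0$ is large enough.
\end{proof}

\subsection{From Adaptive Meshes to Wavelets}

A piecewise polynomial has many significant wavelet coefficients along the facets of its large elements. The next lemma shows that a wave cannot profit from this, because a packet that detects a facet moves away from it.

\begin{lemma}\label{lem:mesh}
With $N=N(u,\eps)$, we have $\sigma_{K^\kappa N}(\W_0w(t))\le C\eps$ for all $t\in[0,T]$.
\end{lemma}

\begin{proof}
For $0\le j<n$, let $I_j'$ consist of the $\alpha\in I_j$ with $K^8\le\lambda_\alpha\tau_j<K^9$. Every band between $K^9/\tau_*$ and $L$ occurs in exactly one $I_j'$. By \eqref{band} and \eqref{recon},
\begin{equation}\label{mixed}
w(t)=\sum_{j<n}\sum_{\alpha\in I_j'}(w(t),\psi_\alpha)\psi_\alpha+w_{\rm low}+\text{negligible},
\end{equation}
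where $w_{\rm low}$ has frequencies at most $CK^9$. Fix $j$, put $\tau=\tau_j\le1/K$, and let $g\in[\tau,2\tau)$ be a power of two. Consider packets of level $j$ with $\lambda\tau\ge K^8/C$. Their apertures are at most $CK^{-4}$. By the localization shown in the Appendix, they and their derivatives are negligible at distance greater than $\tau/K$ from their centers, and so are the wavelets of these bands. Points at $d_{j,\lambda}$-distance $CK^3$ differ by at most $C\tau/K$ in position and $C/K$ in direction.

\emph{Step 1: safe times.} Choose $\eta>0$ with the following property. If a unit vector $\omega$ satisfies $|\nu\cdot\omega|\le\eta$ for all $\nu$ in some $\mathcal V'\subset\mathcal V$, then its orthogonal projection $e$ onto $(\mathcal V')^\perp$ satisfies $|e-\omega|\le\frac14$. Call $(x,\omega)$ \emph{safe} if, for each $\nu\in\mathcal V$, either $|\nu\cdot\omega|\le\eta$ or $x$ has distance at least $\theta\tau$ from the hyperplanes \eqref{planes} with normal $\nu$.

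Let $t_k=t\pm k\tau/k_0\in[0,T]$ for $0\le k\le k_0$. We claim that for suitable constants $k_0$ and $\theta>0$, each $\alpha\in I_j'$ has an index $k=k(\alpha)$ such that all points within $d_{j,\lambda_\alpha}$-distance $CK^3$ of $\Phi_{t_k-t}\X_\alpha$ are safe.

The direction of the ray through $\X_\alpha$ changes by $O(1/K)$ during the time $\tau$. So the $\nu$ with $|\nu\cdot\omega_\alpha|\le\eta/2$ impose no condition. For the other $\nu$, the function $\nu\cdot x$ is monotone along the ray, with speed between two positive constants. The times at which the ray is within $2\theta\tau$ of one of the corresponding hyperplanes therefore form a bounded number of intervals of length $O(\theta\tau)$. Take $k_0$ greater than the number of intervals, and then $\theta$ so small that each interval contains at most one $t_k$. This proves the claim.

\emph{Step 2: regular packets.} Write $z(t_k)=v^k+\W^*\bb^{(k)}+\zeta^k$ as in \eqref{bench}, with $\|\zeta^k\|\le C\eps$. Call $\alpha\in I_j'$ \emph{exceptional} if its center lies within $C_1\tau$ of an element of diameter less than $g$ in one of these $k_0+1$ meshes, or of the center of a wavelet used by one of the $\bb^{(k)}$. Here $C_1$ is a large constant. Call $\alpha$ \emph{regular} otherwise. A ball of radius $C\tau$ contains the centers of at most $C(\lambda\tau)^d$ packets of band $\lambda$. So at most $K^\kappa N$ packets are exceptional.

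Let $\alpha$ be regular and $k=k(\alpha)$. By \eqref{recon},
\[
(w(t),\psi_\alpha)=\sum_{\beta\in I_j}\bigl(U(t-t_k)R\psi_\beta,\psi_\alpha\bigr)\,(z(t_k),\psi_\beta)+\text{negligible},
\]
with a sum over components understood. By Lemmas \ref{lem:matrix} and \ref{lem:geom}(b), we only need to consider $\beta$ with $\lambda_\beta\sim\lambda_\alpha$ and with $\X_\beta$ within distance $CK^3$ of $\Phi_{t_k-t}\X_\alpha$. For these $\beta$, the product $(\W^*\bb^{(k)},\psi_\beta)$ is negligible, since every wavelet involved has a disjoint Fourier support or a distant center.

We show that $(v^k,\psi_\beta)$ is negligible too. The ball of radius $\theta\tau$ about the center of $\psi_\beta$ meets only elements of diameter at least $g$. Since $\X_\beta$ is safe, all facets that meet this ball have normals in $\mathcal V'=\{\nu:|\nu\cdot\omega_\beta|\le\eta\}$. They are thus parallel to the projection $e$ of $\omega_\beta$ onto $(\mathcal V')^\perp$. Hence $(e\cdot\nabla)^{p+1}v^k=0$ in the ball, in the sense of distributions. On the Fourier support of $\psi_\beta$ we have $e\cdot\xi\ge|\xi|/2$. Therefore $\psi_\beta=(e\cdot\nabla)^{p+1}\tilde\psi$, where $\tilde\psi$ has the symbol $\chi/(\ii e\cdot\xi)^{p+1}$ and is localized in the same way as $\psi_\beta$. Split $\tilde\psi$ by a smooth cutoff that is supported in the ball and equals one on half of it. The inner part contributes zero, and the outer part is negligible with all its derivatives.

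Consequently, the coefficients of the regular $\alpha$ with $k(\alpha)=k$ agree, up to negligible errors, with entries of
\[
\W_jU(t-t_k)R\,\W_j^*\W_j\zeta^k .
\]
This vector has norm at most $C\eps$.

\emph{Step 3: conclusion.} There are boundedly many pairs $(j,k)$, so the regular terms in \eqref{mixed} have total norm at most $C\eps$. An exceptional packet has non-negligible wavelet coefficients only in comparable bands and within distance $\tau_j$ of its center. There are at most $CK^{9d}$ of these. Finally, $\W_0w_{\rm low}$ has at most $CK^{9d}$ nonzero entries.
\end{proof}

\subsection{Main Complexity Results}

\begin{theorem}\label{thm:main}
Let $\delta>0$. There are parameters $m,K_0,A_*$ and a constant $C$, depending only on $d,c,T,p,\mathcal V$ and $\delta$, with the following property. For every solution of \eqref{wave} with $\sup_t\|z(t)\|\le1$ and every input \eqref{input}, Algorithm \ref{alg} returns a finite sequence $\bb$ with
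\[
\|z(T)-\W^*\bb\|\le\|\W z(T)-\bb\|\le C\eps
\]
after at most
\[
C\,(\Lambda/\eps)^\delta\,\bigl(N_0+N(u,\eps)\bigr)
\]
operations.
\end{theorem}

\begin{proof}
Let $\mathbf a^0,\dots,\mathbf a^{k_*}$ be the exact coefficient vectors of the modified solution:
\[
\W_0z(0),\ \W_0w(0),\dots,\W_nw(0),\ \W_nw(\tau_*),\dots,\W_nw(T),\dots,\W_0w(T),\ \W_0Dw(T).
\]
By \eqref{recon}, $\mathbf a^k-G^k\mathbf a^{k-1}$ is negligible, and $\|G^k\|\le C$. By Lemma \ref{lem:mesh} and Theorem \ref{thm:sparse},
\[
\sigma_M(\mathbf a^k)\le C\eps\quad\text{for }1\le k<k_*,\qquad M=K^{\kappa m}N(u,\eps).
\]

We prove by induction that $\|\bb^k-\mathbf a^k\|\le2A_*^{k+1}\eps$. For $k=0$ this follows from \eqref{input}. In Step 1(a), compute the entries to accuracy $K^{-q}$ with a large fixed $q$. By Lemma \ref{lem:matrix}, the omitted and inexact entries then contribute at most $\eps$. Thus
\[
\|\tilde\bb^k-\mathbf a^k\|\le(CA_*^k+2)\eps .
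\]
If $A_*$ is large, this is at most $A_*^{k+1}\eps$, and the induction is complete. For $k<k_*$ we also get
\[
\sigma_M(\tilde\bb^k)\le(CA_*^k+2)\eps+C\eps\le A_*^{k+1}\eps .
\]
Hence Step 1(b) leaves at most $M$ entries. Taking real parts at $k=k_*$ and returning to the original solution gives the error bound.

By Lemma \ref{lem:matrix}, each stage needs $O(K^\kappa(N_0+M))$ operations. Sorting costs only a factor $O(\log L)=O(K)$. The total is $O(K^{\kappa m}(N_0+N(u,\eps)))$. Since $K\le C(\Lambda/\eps)^{1/(m^2-1)}$, it suffices to choose $m$ with $\kappa m/(m^2-1)\le\delta$.
\end{proof}

\begin{corollary}
Suppose that $N(u,\eps)=O(\eps^{-1/s})$ and $z(0)\in H^\sigma(\Omega)$ for some $s,\sigma>0$, and let $\delta>0$. Then there are inputs \eqref{input} with $\Lambda=O(\eps^{-1/\sigma})$ and $N_0=O(\eps^{-1/s-\delta})$. From any such input, $z(T)$ is computed within $O(\eps)$ in $O(\eps^{-1/s-2\delta})$ operations.
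\end{corollary}

\begin{proof}
The bands above $C\eps^{-1/\sigma}$ carry at most $\eps$ of $\W z(0)$. Since $z=\operatorname{Re}Dw$, Lemmas \ref{lem:mesh} and \ref{lem:matrix} show that $O(K^\kappa\eps^{-1/s})$ of the remaining entries give accuracy $C\eps$. Apply this with $\eps/C$ in place of $\eps$, and then use Theorem \ref{thm:main} with a smaller $\delta$.
\end{proof}

Up to $\delta$, the work thus has the same exponent as the size of the best adaptive mesh, for every approximation rate $s$.

\section{The Inhomogeneous Wave Equation}\label{sec:source}

We now add a source $f$ to the right-hand side of \eqref{wave}. It may be rough and localized in space, but it must be smooth in time. Let
\[
f(t)=\sum_{\gamma\in E}f_\gamma(t)\psi_\gamma
\]
be a real sum of $N_f$ wavelets in bands $\lambda\le\Lambda$. Assume that $\|(\partial_t^kf_\gamma(t))_\gamma\|\le F_k$ for all $k$ and $t$, and that these derivatives can be evaluated at unit cost. We define $N(u,\eps)$ as before.

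\begin{corollary}
For this problem, $z(T)$ can be computed within $C\eps$ in
\[
C(\Lambda/\eps)^\delta\bigl(N_0+N_f+N(u,\eps)\bigr)
\]
operations, where $C$ also depends on finitely many of the $F_k$.
\end{corollary}

\begin{proof}
Now $\partial_tw+\ii Pw=\ii f$. Split $f=f_{\rm lo}+f_{\rm hi}$ according to whether $\lambda_\gamma<K^2$, and set
\[
w_f(t)=\ii\int_0^tU(t-t')f_{\rm lo}(t')\,dt'+\sum_{k<n}\ii^kP^{-k-1}\partial_t^kf_{\rm hi}(t).
\]
The sum telescopes, and
\[
\partial_tw_f+\ii Pw_f-\ii f=\ii^{n-1}P^{-n}\partial_t^nf_{\rm hi}=O(K^{-2n}).
\]
Hence $w-w_f$ stays within $C\eps$ of the solution of the homogeneous equation with the same initial value.

The integral in $w_f$ is negligible above frequency $K^3$. It is computed in $O(K^\kappa)$ operations by the Galerkin method of the Appendix and composite Gauss quadrature in time. To the sum we apply Lemma \ref{lem:matrix} with $B=DP^{-k-1}$. It follows that, at every time, $\operatorname{Re}Dw_f$ is within $\eps$ of $K^\kappa(N_f+1)$ wavelets, whose coefficients are computed at a comparable cost.

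After division by a constant, the homogeneous solution therefore satisfies \eqref{bench} with tolerance $C\eps$ and with $N(u,\eps)+K^\kappa(N_f+1)$ in place of $N$. Its input has at most $N_0+K^\kappa(N_f+1)$ entries, in bands up to $L\le C(\Lambda/\eps)^2$. Apply Theorem \ref{thm:main} to it with a smaller $\delta$, and add $\operatorname{Re}Dw_f(T)$.
\end{proof}

\appendix
\section{Appendix}

We prove Lemma \ref{lem:matrix}. Write $F=U(t)B$, $\alpha=(\lambda,\omega,y)$ and $\beta=(\lambda',\omega',y')$. Fixed powers of $L$ in the amplitudes do not affect negligibility, and we ignore them.

\emph{Different bands.} Suppose that $\max\{\lambda,\lambda'\}\ge K^2$. If $\lambda<K$, then $\lambda'\ge K\lambda$, and the entry is negligible because $F$ is bounded on every $H^q$. If $\lambda\ge K$, we may use \eqref{wkb}, with $J$ as large as the desired accuracy requires. If $\lambda'/\lambda\notin[1/16,16]$, then $|\nabla_x\varphi(x,\xi)-\xi'|\ge\max\{\lambda,\lambda'\}/C$ for $\xi,\xi'$ in the two Fourier supports. Integration by parts in $x$ shows that the entry is negligible.

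It remains to consider $\lambda\sim\lambda'\ge K^2/16$. Let $l=\max\{j,j'\}$ and
\[
\tau=\tau_{l,\lambda},\qquad\rho=(\lambda\tau)^{-1/2},\qquad r=\tau\rho=1/(\lambda\rho),\qquad d_*=d_{l,\lambda}.
\]
The apertures $\rho_\alpha,\rho_\beta$ lie between $\rho/C$ and $C\sqrt K\rho$. Moreover $1/\lambda\le r\le\lambda^{-1/2}\le C/K$.

\emph{Localization in space.} By Poisson summation and \eqref{wkb}, $F\psi_\alpha$ is, up to normalization and a negligible error, the periodization of
\[
f_\alpha(x)=\int\chi_{\lambda,\omega}(\xi)\,a_J(x,\xi)\,e^{\ii(\varphi(x,\xi)-y\cdot\xi)}\,d\xi .
\]
Following \cite{SSS91}, write the phase as $Y(x)\cdot\xi+\mathcal E(x,\xi)$ with $Y(x)=\nabla_\xi\varphi(x,\omega)-y$. Substitute $\xi=\lambda(\xi_1\omega+\rho_\alpha\xi_\perp)$ with $\xi_\perp\perp\omega$, so that $(\xi_1,\xi_\perp)$ ranges over a bounded set with $\xi_1\ge 1/C$. By homogeneity, $\mathcal E/(\lambda\xi_1)$ is the second order Taylor remainder of $\varphi(x,\cdot)$ at $\omega$, for the increment $\rho_\alpha\xi_\perp/\xi_1$. The $\xi$-derivatives of $\varphi$ of order at least two are $O(|t|)$ on the unit sphere. Hence $\mathcal E$ and all its derivatives in the new variables are $O(|t|\lambda\rho_\alpha^2)=O(K)$.

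Integration by parts shows that $f_\alpha(x)$ is negligible, and rapidly decreasing in $Y$, unless
\begin{equation}\label{Y}
|\omega\cdot Y|\le K^2/\lambda,\qquad|Y-(\omega\cdot Y)\omega|\le K^2/(\lambda\rho_\alpha).
\end{equation}
Let $\X(x)$ denote the right-hand side of \eqref{canon}. By Lemma \ref{lem:geom}(b), \eqref{Y} implies
\begin{equation}\label{near}
d_*(\X(x),\Phi_t\X_\alpha)\le CK^2 .
\end{equation}

For $F=I$ we have $\mathcal E=0$, and the same argument works with $K$ in place of $K^2$. So every packet is negligible, with its derivatives, at distance greater than $2K/(\lambda\rho_\alpha)$ from its center. This is the localization used in Lemma \ref{lem:mesh}. In particular, $\psi_\beta$ is the periodization of a function that is negligible outside the box
\begin{equation}\label{box}
|x-y'|\le CKr,\qquad|\omega'\cdot(x-y')|\le CK/\lambda .
\end{equation}
The entry is therefore negligible unless \eqref{near} holds at some point $x$ of this box.

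\emph{Localization in direction.} Let $\omega''$ be the direction of $\nabla_x\varphi(y',\omega)$. For $|x-y'|\le CKr$ and $\xi$ in the support of $\chi_{\lambda,\omega}$, the direction of $\nabla_x\varphi(x,\xi)$ is within $CK\rho$ of $\omega''$. Suppose that $|\omega''-\omega'|>K^2\rho$. Then $|\nabla_x\varphi(x,\xi)-\xi'|\ge K^2\lambda\rho/C$ on the two Fourier supports. Insert a smooth cutoff to a ball of radius $CKr$ about $y'$, and substitute $x=y'+Kr\tilde x$. The phase $\varphi(x,\xi)-x\cdot\xi'$ now has gradient at least $K^3/C$, while its higher derivatives are $O(\lambda K^2r^2)=O(K^2)$. So the entry is negligible.

If instead $|\omega''-\omega'|\le K^2\rho$, then $d_*(\X(x),\X_\beta)\le CK^2$ on the box \eqref{box}. Together with \eqref{near}, this gives $d_*(\Phi_t\X_\alpha,\X_\beta)\le CK^2\le K^3$. Thus $\beta$ is a neighbor.

\emph{Listing the neighbors.} Lemma \ref{lem:geom}(a) bounds their number by $K^\kappa$. To list them, compute $\Phi_t\X_\alpha$, run through the nearby directions of the grid, and for each direction run through the points of $\mathcal Y$ in a box. The margin between $CK^2$ and $K^3$ makes errors in $\Phi_t\X_\alpha$ of size $K^{-q}$ harmless.

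\emph{Computing the entries.} We have $\varphi(x,\xi)=y_0\cdot\xi$, where $y_0$ is the starting point of the ray with initial direction $\xi/|\xi|$ that reaches $x$ at time $t$. For small $\tau_*$, a contractive fixed-point iteration finds $y_0$. Along that ray, the Taylor coefficients of $\varphi$ and of the terms of $a_J$, up to suitable fixed orders, solve a finite system of smooth ordinary differential equations. A Runge--Kutta method of high fixed order with $K$ steps therefore evaluates $\varphi$, $\nabla_\xi\varphi$ and $a_J$ with error $O(K^{-q})$ in $O(K\log K)$ operations.

Under \eqref{Y}, the $k$-th derivatives of the rescaled integrand of $f_\alpha(x)$ are $O(K^{2k})$. By Poisson summation, the trapezoidal rule with spacing $K^{-3}$ has negligible error. At most $CK^d$ translates of $x$ satisfy \eqref{Y}. So $F\psi_\alpha$ can be evaluated at any point in $O(K^\kappa)$ operations, and so can $\psi_\beta$.

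For the integral over $x$, use the coordinates $x=y'+\tilde x_1\omega'/\lambda+r\tilde x_\perp$ and a smooth cutoff to twice the box \eqref{box}. The box then has size $O(K)$. For a neighbor $\beta$, the component of $\nabla_x\varphi(x,\xi)-\xi'$ orthogonal to $\omega'$ is $O(K^3\lambda\rho)$. Hence the phases $\varphi(x,\xi)-x\cdot\xi'$ have first derivatives $O(K^3)$ and higher derivatives $O(\lambda r^2)=O(1)$ in $\tilde x$. The trapezoidal rule with spacing $K^{-4}$ has $O(K^{5d})$ nodes and negligible error.

\emph{Low bands.} Finally let $\lambda,\lambda'<K^2$. Multiplication by $c^2$ and differentiation are carried out on Fourier coefficients, with negligible truncation at degree $K^3$. It remains to apply a function $G(\mu)=e^{-\ii t\sqrt\mu}\mu^{-k/2}$, $|t|\le T$, of $\mathcal A=P^2$ to a trigonometric polynomial $v$ of mean zero and degree at most $K^3$.

Let $\mathcal A_K$ be the Galerkin matrix of $\mathcal A$ on the polynomials of mean zero and degree at most $K^4$. The group $e^{\ii s\mathcal A}$ is uniformly bounded on every $H^q$. By Duhamel's formula, $\|(e^{\ii s\mathcal A}-e^{\ii s\mathcal A_K})v\|$ is at most $1+|s|$ times a negligible quantity. The spectrum of $\mathcal A_K$ lies in an interval $[C^{-1},CK^8]$, and so does the spectral measure of $v$ for $\mathcal A$, up to a negligible part. We may thus cut $G$ off smoothly outside this interval, after which $\int(1+|s|)|\hat G(s)|\,ds$ is bounded by a power of $K$. By Fourier inversion, $G(\mathcal A)v-G(\mathcal A_K)v$ is negligible. The matrix $\mathcal A_K$ has dimension $O(K^{4d})$, so it can be assembled and diagonalized to accuracy $K^{-q}$ in $O(K^\kappa)$ operations. \rule{0.5em}{0.5em}

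\end{document}
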